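\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[hmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calV}{\mathcal{V}}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\nc}{nc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\GL}{GL}

\title{A Hadwiger theorem for normed spaces}
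\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Holmes-Thompson intrinsic volumes of smooth normed spaces are continuous valuations that are preserved by affine isometric embeddings. We prove that every family of valuations with this property is a linear combination of them. Nothing is assumed about the dependence of the family on the norm. We also show that, among all definitions of volume in normed spaces, each of the following properties singles out that of Holmes and Thompson: it extends to a valuation in codimension two; it has a non-negative Crofton measure in codimension one; totally geodesic submanifolds of Finsler manifolds are minimal. As an application, the multiples of the Euler characteristic are the only smooth valuations that obey the Weyl principle in Finsler geometry.
\end{abstract}
\maketitle

\section{Introduction}

A norm determines the length of curves, but it does not determine the volume of submanifolds of higher dimension. The question of which volume to use has accompanied Finsler geometry since the work of H.~Busemann \cite{busemann}, see \cite{AT} for a survey. A \emph{definition of $k$-volume} $\calV$ assigns a Lebesgue measure to each $k$-dimensional normed space, so that Euclidean spaces receive their usual measure and linear bijections of norm at most one do not increase volume. Busemann's definition, which gives the Hausdorff measure, and Gromov's mass and mass* are examples, and for $k\geq 2$ there is an infinite-dimensional family of others. Each of them induces a volume on the $k$-dimensional submanifolds of any Finsler manifold.

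The definition of R.D.~Holmes and A.C.~Thompson \cite{HT} gives the unit cube in $(\RR^k,h)$ the volume $\vol(K_h)/\kappa_k$, where $K_h$ is the convex body with support function $h$ and $\kappa_k$ is the volume of the Euclidean unit ball. With this choice, much of Euclidean integral geometry survives in \emph{Minkowski spaces}. By this we mean finite-dimensional spaces $V$ with a (symmetric) norm $F$ such that $F^2$ is smooth and has positive definite Hessian away from the origin. R.~Schneider and J.A.~Wieacker \cite{SW} and J.C.~\'Alvarez Paiva and E.~Fernandes \cite{AF} established Crofton formulas. Consequently the Holmes-Thompson $k$-volume extends to an even, $k$-homogeneous, translation-invariant, continuous valuation $\mu_k^F$ on the space $\calK(V)$ of non-empty compact convex sets. These \emph{Holmes-Thompson intrinsic volumes} were studied by A.~Bernig \cite{bernig}. Moreover, totally geodesic submanifolds of Finsler manifolds are minimal, as shown by \'Alvarez Paiva and G.~Berck \cite{AB} for hypersurfaces and by Berck \cite{berck} in general.

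The valuations $\mu^F_k$ are preserved by affine isometric embeddings. D.~Faifman and T.~Wannerer \cite{FW} call this the \emph{linear Weyl principle}. They disproved the conjecture of J.H.G.~Fu that the full Weyl principle holds, that is, that the restriction of $\mu_k^F$ to a submanifold depends only on the induced Finsler metric. They also raised the question of which other definitions of volume extend to valuations, and noted that no other example is known.

Known uniqueness results either require additional structure or concern particular cases. It is observed in \cite{FW} that no other definition can produce valuations forming an algebra under the Alesker product. M.~Ludwig \cite{ludwig} characterized the Holmes-Thompson area of hypersurfaces under the assumption that it is a valuation in the unit ball as well. Schneider \cite{schneider97} found particular normed spaces in which only the Holmes-Thompson area has a Crofton formula, which constrains a definition of volume on the subspaces of those spaces. For Busemann's definition, counterexamples to Crofton formulas and to the minimality of totally geodesic submanifolds appear in \cite{schneider01,AB}.

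\subsection{Main results}
Our first result classifies the valuations satisfying the linear Weyl principle. We write $\mu_0^F=\chi$ for the Euler characteristic.

\begin{MainTheorem}\label{thm:hadwiger}
Let a continuous valuation $\varphi^F\colon\calK(V)\to\RR$ be assigned to every Minkowski space $(V,F)$. Assume that $\varphi^{F'}(eK)=\varphi^F(K)$ for every affine isometric embedding $e\colon (V,F)\to(V',F')$ and every $K\in\calK(V)$. Then there are real constants $c_0,c_1,\dots$, independent of $(V,F)$, such that
\[\varphi^F=\sum_{k=0}^{\dim V}c_k\,\mu_k^F.\]
\end{MainTheorem}

No continuity, monotonicity or measurability in $F$ is required. For Euclidean spaces the statement follows from Hadwiger's theorem, and there are Riemannian and pseudo-Riemannian versions \cite{FuW,BFS}. In those settings the flat models have large isometry groups. A generic Minkowski space has no isometries other than translations and point reflections, so its invariant valuations form an infinite-dimensional space. The rigidity in Theorem~\ref{thm:hadwiger} comes from comparing different spaces.

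For a definition of volume, a single ambient dimension suffices. A \emph{Crofton measure} for $\calV$ on an $n$-dimensional normed space is a translation-invariant signed Radon measure on the affine $(n-k)$-planes, such that the volume of each $k$-dimensional compact convex set is the measure of the set of planes meeting it.

\begin{MainTheorem}\label{thm:crofton}
Let $\calV$ be a definition of $k$-volume, $k\geq2$, and fix $n\geq k+2$. The following are equivalent.
\begin{enumerate}
\item $\calV$ is the Holmes-Thompson volume.
\item On every $n$-dimensional Minkowski space, $\calV$ extends to a continuous translation-invariant valuation.
\item On every $n$-dimensional Minkowski space, $\calV$ has a Crofton measure.
\item On every $(k+1)$-dimensional Minkowski space, $\calV$ has a non-negative Crofton measure.
\end{enumerate}
\end{MainTheorem}

The bound on $n$ is sharp. In dimension $k+1$ every definition of $k$-volume extends to a valuation, namely half the surface area. Condition (4) says that the isoperimetrix is always a zonoid.

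Next we prove the converse of the theorem of \'Alvarez Paiva and Berck. A definition of volume need not depend differentiably on the norm, so we call a $k$-dimensional submanifold $M$ of a Finsler manifold \emph{$\calV$-minimal} if
\[\liminf_{t\to0}\frac{\calV(M_t)-\calV(M)}{|t|}\geq0\]
for every smooth compactly supported variation $M_t$. Here volumes are computed on a compact piece containing the support of the variation. When the first variation exists, the condition means that it vanishes. A Finsler metric on an open convex set is \emph{projective} if its geodesics are straight lines.

\begin{MainTheorem}\label{thm:minimal}
Let $\calV$ be a definition of $k$-volume, $k\geq 2$. The following are equivalent.
\begin{enumerate}
\item $\calV$ is the Holmes-Thompson volume.
\item Every $k$-dimensional totally geodesic submanifold of a Finsler manifold is $\calV$-minimal.
\item Hyperplanes are $\calV$-minimal for every projective Finsler metric on an open convex subset of $\RR^{k+1}$.
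\end{enumerate}
\end{MainTheorem}

Finally, Theorem~\ref{thm:hadwiger} turns the counterexample of \cite{FW} into a classification.

\begin{MainTheorem}\label{thm:weyl}
Let a smooth valuation $\varphi^M$ be assigned to every submanifold $M$ of every Minkowski space. Assume that $e^*\varphi^N=\varphi^M$ for every embedding $e\colon M\to N$ preserving the induced Finsler metrics. Then there is a constant $c$ such that $\varphi^M=c\chi$ for all $M$.
\end{MainTheorem}

Thus Fu's conjecture cannot be repaired by changing the valuations, nor by restricting it to a single positive degree.

\subsection{Plan of the paper}
Section~\ref{sec:background} collects the facts on valuations that we use and introduces polynomial norms. In Section~\ref{sec:equations} we show that a volume which extends to a valuation, viewed as a function of the coefficients of a polynomial norm, solves an elliptic equation and is therefore analytic. In Section~\ref{sec:solving} we determine its Taylor series at the Euclidean norm. Theorems~\ref{thm:hadwiger} and~\ref{thm:weyl} are deduced in Section~\ref{sec:weyl}. Theorems~\ref{thm:crofton} and~\ref{thm:minimal} are proved in Section~\ref{sec:volumes}, where the two statements about hypersurfaces are treated by separate arguments. Section~\ref{sec:problems} contains remarks and questions.

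\section{Background and preparation}\label{sec:background}

\subsection{Valuations}
Let $\Val(V)$ be the space of continuous translation-invariant valuations on $\calK(V)$, with the topology of uniform convergence on compact sets. Let $\Val_k(V)$ and $\Val_k^+(V)$ consist of the $k$-homogeneous and the even $k$-homogeneous elements. We use the following theorems, see \cite[Chapter 6]{schneider_book}.
\begin{itemize}
\item (McMullen, Hadwiger) $\Val(V)=\bigoplus_{k=0}^{\dim V}\Val_k(V)$. The first summand is spanned by $\chi$, and the last by a Lebesgue measure.
\item (Klain) An element of $\Val_k^+(V)$ is determined by its restrictions to the $k$-dimensional subspaces.
\item (Alesker \cite{alesker_irr}) $\Val_k^+(V)$ has no non-zero proper closed $\GL(V)$-invariant subspace. In particular, the valuations $K\mapsto\vol(\pi K)$, with $\pi\colon V\to\RR^k$ linear, span a dense subspace.
\end{itemize}

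Smooth valuations \cite{alesker_manifolds} are needed only for Theorem~\ref{thm:weyl}. They are the functionals $X\mapsto\int_X\eta+\int_{\nc(X)}\zeta$ on compact submanifolds with corners, where $\eta,\zeta$ are smooth forms and $\nc(X)$ is the conormal cycle. A translation-invariant smooth valuation on $V$ can be represented by translation-invariant forms. It defines an element of $\Val(V)$, and is determined by that element. The valuations $\mu_k^F$ are smooth \cite{bernig}.

\subsection{Volume functionals}
\begin{definition}
A \emph{volume functional} is a real function $\Phi$ on the Minkowski norms on $\RR^k$ such that
\begin{equation}\label{eq:equivariance}
\Phi(h\circ g)=|\det g|\,\Phi(h),\qquad g\in\GL(k).
\end{equation}
It \emph{extends on} a Minkowski space $(V,F)$ if there is $\varphi\in\Val_k^+(V)$ with $\varphi(\iota[0,1]^k)=\Phi(F\circ\iota)$ for all linear injections $\iota\colon\RR^k\to V$.
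\end{definition}

Allowing all $\varphi\in\Val(V)$ would make no difference, as one can pass to the even $k$-homogeneous component. Note that $\Phi(\lambda h)=\lambda^k\Phi(h)$ for $\lambda>0$. The functional $\Phi^{HT}(h)=\vol(K_h)/\kappa_k$ extends on every Minkowski space.

A definition of $k$-volume gives the volume functional $\Phi(h)=\calV_{(\RR^k,h)}([0,1]^k)$, which is defined on all norms and is monotone in $h$. By monotonicity and homogeneity, it is locally Lipschitz with respect to the uniform norm on $S^{k-1}$.

\begin{lemma}\label{lem:extension}
Every Minkowski norm $h$ on $\RR^k$ is the restriction of a Minkowski norm on $\RR^k\times\RR^l$.
\end{lemma}
\begin{proof}
For small $\delta>0$, a regularized maximum of $h(z)^2$ and $\delta(1+|z|^2)$ is a smooth even function $g$ on $\RR^k$ with positive definite Hessian, equal to $h^2$ on $\{h\geq\frac12\}$. Take the norm with unit ball $\{(z,x):g(z)+|x|^2\leq1\}$.
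\end{proof}

\subsection{Polynomial norms}
From now on $k\geq 2$ unless stated otherwise, and $D\geq4$ denotes an even integer. Let $\calP_j$ be the space of homogeneous polynomials of degree $j$ on $\RR^k$. Let $\Omega_D=\Omega_D(\RR^k)\subset\calP_D$ be the open convex cone of polynomials whose Hessian is positive definite away from the origin. Equivalently, $P\in\Omega_D$ if $P=h^D$ for a Minkowski norm $h$. We call such $h$ a \emph{polynomial norm}, and for a volume functional $\Phi$ we put
\[\Phi_D\colon\Omega_D\to\RR,\qquad\Phi_D(P)=\Phi(P^{1/D}).\]
If $\varepsilon>0$ is so small that $P-\varepsilon|z|^D\in\Omega_D$, then
\begin{equation}\label{eq:RP}
R_P(z,x)=P(z)-\varepsilon|z|^D+\varepsilon(|z|^2+|x|^2)^{D/2}
\end{equation}
is an extension of $P$ lying in $\Omega_D(\RR^k\times\RR^l)$.

\begin{lemma}\label{lem:density}
Every Minkowski norm $h$ on $\RR^k$ is a limit of polynomial norms in $C^\infty(S^{k-1})$.
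\end{lemma}
\begin{proof}
The boundary of $K=K_h$ is smooth and positively curved. Put
\[P_D(z)=\int_{\partial K}\langle z,\xi\rangle^D\,d\xi,\qquad N_D=P_D/h^D.\]
For $z\in S^{k-1}$, the function $|\langle z,\cdot\rangle|/h(z)$ on $\partial K$ attains its maximum $1$ exactly at $\pm\nabla h(z)$, and these maxima are non-degenerate. By the Morse lemma with parameters, locally in $z$ we have
\[N_D(z)=\int_{\RR^{k-1}}e^{-D|y|^2}a(z,y)\,dy+r_D(z).\]
Here $a\geq0$ is smooth, independent of $D$ and compactly supported in $y$, with $a(z,0)>0$, while $r_D$ and each of its derivatives decay exponentially in $D$. Hence $D^{(k-1)/2}N_D$ is bounded in $C^\infty(S^{k-1})$ and bounded away from zero. It follows that $D^{-1}\log N_D\to0$, and so $P_D^{1/D}\to h$ in $C^\infty(S^{k-1})$. In particular, $P_D\in\Omega_D$ for large $D$.
\end{proof}

\section{The differential equations}\label{sec:equations}

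\subsection{An equation on the Grassmannian}
The restrictions of an even valuation to $k$-planes are constrained once the ambient dimension is at least $k+2$. S.~Alesker and J.~Bernstein \cite{AlBe} described the constraint in terms of representation theory. Faifman and G.C.~Hofst\"atter \cite{FH} showed that it is detected in dimension $k+2$, and suggested that it might be expressed by differential equations. We need only a necessary condition, which is given by the cube of F.~John's ultrahyperbolic operator \cite{john}.

Fix independent linear forms $\ell_1,\ell_2$ on $\RR^k$ and write $L=(\ell_1,\ell_2)\colon\RR^k\to\RR^2$. For a real $2\times2$ matrix $X$ put
\[\iota_X(z)=(z,XLz)\in\RR^k\times\RR^2,\qquad
\Box=\frac{\partial^2}{\partial X_{11}\partial X_{22}}-\frac{\partial^2}{\partial X_{12}\partial X_{21}}.\]

\begin{lemma}\label{lem:john}
For $\varphi\in\Val_k^+(\RR^{k+2})$, the function $f(X)=\varphi(\iota_X[0,1]^k)$ satisfies $\Box^3f=0$ in the sense of distributions.
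\end{lemma}
\begin{proof}
By Alesker's theorem we may assume that $\varphi(K)=\vol(\pi K)$ with $\pi(z,x)=Bz+Cx$. By continuity we may also assume that $B$ and $N=LB^{-1}C$ are invertible. Then
\[f(X)=|\det(B+CXL)|=|\det B\,\det N|\cdot|\det(N^{-1}+X)|,\]
so it remains to show that $\Box^3|\det X|=0$.

Away from $X=0$ the determinant is a submersion, and for a distribution $g(t)$ on $\RR$ we have $\Box(g\circ\det)=(2g'+tg'')\circ\det$. The operator $g\mapsto 2g'+tg''$ acts by
\[|t|\mapsto2\sign t\mapsto4\delta\mapsto0.\]
Thus $\Box^3|\det X|$ is supported at the origin of $\RR^4$. Being homogeneous of degree $-4$, it is a multiple of the delta measure. Interchanging the rows of $X$ preserves $|\det X|$ and the delta measure, but changes the sign of $\Box^3$. Hence the multiple is zero.
\end{proof}

\subsection{Equations on the space of polynomials}
For $\alpha\in\calP_D$, let $\partial_\alpha$ be the derivative in direction $\alpha$ on the vector space $\calP_D$. We regard $T\in\calP_D\otimes\calP_D$ as a polynomial $T(z,w)=\sum_i\alpha_i(z)\beta_i(w)$, and put $\partial_T=\sum_i\partial_{\alpha_i}\partial_{\beta_i}$. By a \emph{minor} we mean a polynomial
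\[\omega(z,w)=\ell_1(z)\ell_2(w)-\ell_2(z)\ell_1(w)\]
with $\ell_1,\ell_2$ independent linear forms. In particular, we have the minors $\omega_{ij}=z_iw_j-z_jw_i$.

Call a volume functional \emph{admissible} if it extends on every $(k+2)$-dimensional Minkowski space and all the functions $\Phi_D$ are continuous. The admissible functionals form a vector space containing $\Phi^{HT}$.

\begin{proposition}\label{prop:system}
Let $\Phi$ be admissible, and let $(p,q)$ be $(3,1)$ or $(1,3)$. Let $T=\omega(z,w)^p\alpha(z)\beta(w)$, where $\omega$ is a minor and $\alpha,\beta\in\calP_{D-p}$. Then $\partial_T^{\,q}\Phi_D=0$ on $\Omega_D$ in the sense of distributions.
\end{proposition}
\begin{proof}
Let $P$ range over a small ball in $\Omega_D$. Take $l=2$ in \eqref{eq:RP}, and fix $\varepsilon$ that works on a slightly larger closed ball. It suffices to prove the equation for the smooth function $U=\Phi_D*\rho$, where $\rho$ is a mollifier on $\calP_D$ with small support.

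For small $s,t$ put $R=R_P+s\,x_1^p\alpha(z)+t\,x_2^p\beta(z)$. Regarding $Q\in\supp\rho$ as a polynomial on $\RR^{k+2}$ independent of $x$, we have $R-Q\in\Omega_D(\RR^{k+2})$ and
\[U(R\circ\iota_X)=\int\Phi_D\big((R-Q)\circ\iota_X\big)\rho(Q)\,dQ.\]
Since $\Phi$ extends for each of the norms $(R-Q)^{1/D}$, Lemma~\ref{lem:john} shows that this function of $X$ is annihilated by $\Box^3$. It is smooth in $(X,s,t)$ near zero. Applying $\partial_s^q\partial_t^q$ at $s=t=0$, we find that $\Box^3$ annihilates
\[\big(\partial_{a^p\alpha}^{\,q}\,\partial_{b^p\beta}^{\,q}\,U\big)(R_P\circ\iota_X),
\qquad a=X_{11}\ell_1+X_{12}\ell_2,\quad b=X_{21}\ell_1+X_{22}\ell_2.\]
The operator in parentheses is homogeneous in $X$ of degree $2pq=6$, which is the order of $\Box^3$. When evaluating at $X=0$ we may therefore replace $R_P\circ\iota_X$ by $P$, and obtain
\[\Box^3\big(\partial_{a^p\alpha}^{\,q}\,\partial_{b^p\beta}^{\,q}\,U\big)(P)=0.\]
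For commuting variables $u_j,v_j$ one has
\[\Box^3\big[(X_{11}u_1+X_{12}u_2)^3(X_{21}v_1+X_{22}v_2)^3\big]=36\,(u_1v_2-u_2v_1)^3.\]
If $p=3$, take $u_j=\ell_j(z)$ and $v_j=\ell_j(w)$. If $p=1$, take $u_j=\partial_{\ell_j\alpha}$ and $v_j=\partial_{\ell_j\beta}$. In both cases we get $36\,\partial_T^{\,q}U(P)=0$.
\end{proof}

Together with \eqref{eq:equivariance}, these equations resemble the tautological systems satisfied by period integrals \cite{LSY}. The equations of order six give regularity, and those of order two will give uniqueness.

\begin{corollary}\label{cor:analytic}
If $\Phi$ is admissible, then $\Phi_D$ is real analytic on $\Omega_D$.
\end{corollary}
\begin{proof}
The function $\Phi_D$ is homogeneous of degree $k/D$. With $\mathcal E$ the Euler vector field of $\calP_D$, it is therefore annihilated by
\[\sum_T\partial_T^{\,6}+(\mathcal E-k/D)^{12},\]
where $T$ runs over all $\omega_{ij}\alpha(z)\beta(w)$ with $i<j$ and monomials $\alpha,\beta\in\calP_{D-1}$. The principal symbol of this operator at $P\in\Omega_D$ and a real covector $\lambda\in\calP_D^*$ is
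\[\sum_{i,j,\alpha,\beta}\big(\lambda(z_i\alpha)\lambda(z_j\beta)-\lambda(z_j\alpha)\lambda(z_i\beta)\big)^6+\lambda(P)^{12}.\]
Suppose it vanishes. Then the bilinear form $(\ell,\alpha)\mapsto\lambda(\ell\alpha)$ on $\calP_1\times\calP_{D-1}$ has rank at most one. Hence there is $u\in\RR^k\setminus\{0\}$ such that $\lambda(\ell\alpha)=0$ whenever $\ell(u)=0$. Such products span the polynomials vanishing at $u$, so $\lambda$ is a multiple of evaluation at $u$. As $\lambda(P)=0$ and $P(u)>0$, we get $\lambda=0$.

The operator is thus elliptic with analytic coefficients, and its distributional solutions are analytic \cite[Theorem 8.6.1]{hormander}.
\end{proof}

\section{Solving the equations}\label{sec:solving}

Let $\calA$ be the algebra of even polynomial functions on $S^{k-1}$. By restriction, $\calP_2\subset\calP_4\subset\dots$ are subspaces of $\calA$, and $\calA$ is their union. We identify $\calA\otimes\calA$ with the polynomial functions on $S^{k-1}\times S^{k-1}$ that are even in each variable. Let $J\subset\calA\otimes\calA$ be the span of all $\omega(z,w)^3\alpha(z)\beta(w)$, where $\omega$ is a minor and $\alpha,\beta$ are odd polynomials.

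The next lemma expresses the fact that at each point of the sphere, a function agrees to second order with a quadratic form.

\begin{lemma}\label{lem:osculation}
$\calA\otimes\calA=\calP_2\otimes\calA+J$.
\end{lemma}
\begin{proof}
Let $I$ be the ideal generated by the $\omega_{ij}$ in the ring of polynomial functions on $S^{k-1}\times S^{k-1}$. A product of three generators has the form $\langle\tau,(z\wedge w)^{\otimes3}\rangle$ for some tensor $\tau$. We may replace $\tau$ by its orthogonal projection to the span of the tensors $(u\wedge v)^{\otimes3}$, so the product is a linear combination of cubes of minors. Taking the part that is even in each variable, we see that
\begin{equation}\label{eq:I3}
I^3\cap(\calA\otimes\calA)\subset J.
\end{equation}

Put $t=\langle z,w\rangle$ and $y=z-tw$. Then $y_i=\sum_jw_j\omega_{ij}\in I$ and $t^2=1-|y|^2$. For $\alpha\in\calP_D$, expanding $\alpha(tw+y)$ in $y$ gives, modulo $I^3$,
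\begin{align*}
\alpha(z)&\equiv(1-|y|^2)^{D/2-1}\Big(t^2\alpha(w)+t\,d\alpha_w(y)+\tfrac12d^2\alpha_w(y,y)\Big)\\
&\equiv t^2\alpha(w)+t\,d\alpha_w(y)+\tfrac12d^2\alpha_w(y,y)-(\tfrac D2-1)|y|^2\alpha(w).
\end{align*}
Both $t$ and $y$ are linear in $z$, while $t$ is odd and $y$ is even in $w$. Hence the last expression lies in $\calP_2\otimes\calA$. It remains to multiply by $\beta(w)$, $\beta\in\calA$, and apply \eqref{eq:I3}.
\end{proof}

\begin{proposition}\label{prop:uniqueness}
Let $\Phi$ be admissible, and let $c$ be its value on the Euclidean norm. Then $\Phi=c\,\Phi^{HT}$ on all polynomial norms.
\end{proposition}
\begin{proof}
Put $\Psi=\Phi-c\,\Phi^{HT}$ and suppose that some $\Psi_D$ is not identically zero. As $\Omega_D$ is connected, Corollary~\ref{cor:analytic} shows that $\Psi_D$ vanishes to finite order at $|z|^D$. Let $r\geq1$ be the smallest order of vanishing that occurs as $D$ varies, and consider the symmetric $r$-linear forms
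\[B_D=D^r\,d^r\Psi_D\big|_{|z|^D}\qquad\text{on }\calP_D.\]
For $m\geq1$ we have $\Psi_D(P)=\Psi_{mD}(P^m)$. The differential of $P\mapsto P^m$ at $|z|^D$ is multiplication by $m|z|^{(m-1)D}$, and the derivatives of $\Psi_{mD}$ of order less than $r$ vanish at $|z|^{mD}$. By the chain rule, $B_D$ is the restriction of $B_{mD}$. The forms $B_D$ thus define a single form $B\neq0$ on $\calA$. By \eqref{eq:equivariance} it is $\mathrm O(k)$-invariant.

Differentiating \eqref{eq:equivariance} gives, for every $k\times k$ matrix $Y$,
\[d\Psi_D|_P\big(\langle\nabla P(z),Yz\rangle\big)=\tr Y\cdot\Psi_D(P).\]
Substitute $P=|z|^D+s\alpha$ and compare the coefficients of $s^{r-1}$. The right-hand side is $O(s^r)$, so $B(\langle Yz,z\rangle,\alpha,\dots,\alpha)=0$. By polarization,
\begin{equation}\label{eq:quadrics}
B(\gamma,\alpha_2,\dots,\alpha_r)=0\qquad\text{for all }\gamma\in\calP_2,\ \alpha_2,\dots,\alpha_r\in\calA.
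\end{equation}

If $r=1$, then $B$ is an $\mathrm O(k)$-invariant linear functional that vanishes on the constants. Averaging over $\mathrm O(k)$ in each $\calP_D$ shows that $B=0$.

If $r\geq2$, fix $\alpha_3,\dots,\alpha_r\in\calA$ and regard $b=B(\cdot,\cdot,\alpha_3,\dots,\alpha_r)$ as a functional on $\calA\otimes\calA$. Let $T=\omega^3\alpha(z)\beta(w)$ be a generator of $J$. For large $D$ we can represent $\alpha,\beta$ by elements of $\calP_{D-3}$ and the $\alpha_i$ by elements of $\calP_D$. Proposition~\ref{prop:system} gives $\partial_{\alpha_3}\cdots\partial_{\alpha_r}\partial_T\Psi_D=0$, whence $b(T)=0$. By \eqref{eq:quadrics} and Lemma~\ref{lem:osculation}, $b=0$. So $B=0$ in this case too, a contradiction.
\end{proof}

\section{The Weyl principle}\label{sec:weyl}

\subsection{The linear principle}
In Theorem~\ref{thm:hadwiger}, continuity in the norm has to be replaced by continuity of a single valuation on a larger space.

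\begin{proposition}\label{prop:noregularity}
A volume functional $\Phi$ that extends on every Minkowski space is a multiple of $\Phi^{HT}$.
\end{proposition}
\begin{proof}
We first check that $\Phi_D$ is continuous near a given $P\in\Omega_D$. Let $\alpha_1,\dots,\alpha_l$ be a basis of $\calP_{D-1}$. For small $\delta>0$,
\[R(z,x)=R_P(z,x)+\delta\sum_jx_j\alpha_j(z)\]
lies in $\Omega_D(\RR^k\times\RR^l)$. Consider the map $A\mapsto R(z,Az)$ from $l\times k$ matrices to $\Omega_D$. It sends $0$ to $P$, and its differential there, $A\mapsto\delta\sum_j(Az)_j\alpha_j$, is surjective. Its composition with $\Phi_D$ is continuous, because $\Phi$ extends for the norm $R^{1/D}$. Taking a local section, we see that $\Phi_D$ is continuous near $P$.

Thus $\Phi$ is admissible. By Proposition~\ref{prop:uniqueness} we may subtract a multiple of $\Phi^{HT}$ and assume that $\Phi$ vanishes on polynomial norms.

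Let $h$ be any Minkowski norm on $\RR^k$, and extend it by Lemma~\ref{lem:extension} to a Minkowski norm $F_0$ on $\RR^k\times\RR^k$. Put $t_j=2^{-j}$, and choose $\tau_j\in C_c^\infty(0,\infty)$ with disjoint supports and $\tau_j(t_j)=1$. Define
\[F(z,x)=F_0(z,x)+\sum_{j\geq1}\tau_j(|x|/|z|)\,\big(h_j(z)-F_0(z,t_jz)\big),\]
where the $h_j$ are polynomial norms. By Lemma~\ref{lem:density} they can be chosen so that the $j$th summand has $C^{j+1}$-norm at most $\varepsilon2^{-j}$ on the unit sphere. For small $\varepsilon$, the function $F$ is then a Minkowski norm, with $F(z,0)=h(z)$ and $F(z,t_jz)=h_j(z)$. Since $\Phi$ extends for $F$, its value on the norm $z\mapsto F(z,tz)$ is continuous in $t$. Hence $\Phi(h)=\lim_j\Phi(h_j)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hadwiger}]
Translations and the map $v\mapsto-v$ are isometries, so $\varphi^F$ is an even element of $\Val(V)$. The McMullen decomposition commutes with pullback by linear maps. Hence for each $k$ the components $\varphi^F_k\in\Val_k^+(V)$ again satisfy the hypothesis. Clearly $\varphi_0^F=c_0\chi$, with $c_0$ independent of $F$.

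For $k\geq1$ and a Minkowski norm $h$ on $\RR^k$, put $\Phi(h)=\varphi_k^h([0,1]^k)$. Since $\varphi_k^h$ is a multiple of the Lebesgue measure, $\Phi$ is a volume functional, and $\varphi^F_k$ extends it on $(V,F)$. Therefore $\Phi=c_k\Phi^{HT}$: for $k=1$ by \eqref{eq:equivariance}, and for $k\geq2$ by Proposition~\ref{prop:noregularity}. Klain's theorem now gives $\varphi_k^F=c_k\mu_k^F$.
\end{proof}

\subsection{The full principle}
We use the following result of Faifman and Wannerer \cite[Theorem B and Proposition 2.7]{FW}. There are a submanifold $M$ of a linear space $V$ and Minkowski norms $F',F''$ on $V$ that agree on all tangent spaces of $M$, such that the restriction of $\nu=\mu_1^{F'}-\mu_1^{F''}$ to $M$ is non-zero. We transfer this example to higher degrees by taking products.

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
By Theorem~\ref{thm:hadwiger}, the valuation assigned to a submanifold $N$ of a Minkowski space with norm $F$ is $\sum_jc_j\mu_j^F|_N$. Suppose that $c_k\neq0$ for some $k\geq1$. As $\mu_j^{\lambda F}=\lambda^j\mu_j^F$, rescaling the norms shows that
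\begin{equation}\label{eq:weylk}
\mu_k^{F}|_N=\mu_k^{\tilde F}|_N\quad\text{whenever $F$ and $\tilde F$ agree on the tangent spaces of $N$.}
\end{equation}

Take $M\subset V$ as above, put $G=F'-F''$, and fix a Euclidean structure on $V$. Let $\tau\in C_c^\infty(\RR)$ be non-negative with $\tau(0)=1$. For small $\varepsilon$,
\[F_\varepsilon(v,t)=|(v,t)|+\varepsilon\,G(v)\,\tau(|t|^2/|v|^2)\]
is a Minkowski norm on $V\times\RR^{k-1}$. It is independent of $\varepsilon$ on the tangent spaces of $M\times\RR^{k-1}$.

If $\psi\in\Val_j^+(W\times\RR)$ is smooth, then $\psi(X\times[0,T])$ is an affine function of $T>0$, and its slope is a smooth valuation of $X$ lying in $\Val_{j-1}^+(W)$. Indeed, $\nc(X\times[0,T])$ consists of $\nc(X)\times[0,T]$ and two end pieces that change with $T$ only by translation. The slope is obtained by contracting the translation-invariant forms representing $\psi$ with the unit vector of $\RR$.

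Applying this operation $k-1$ times to $\mu_k^{F_\varepsilon}$ produces a smooth $\psi_\varepsilon\in\Val_1^+(V)$ with
\[\psi_\varepsilon([0,v])=\mu_k^{F_\varepsilon}\big([0,v]\times[0,1]^{k-1}\big).\]
By \eqref{eq:weylk}, $\psi_\varepsilon|_M$ does not depend on $\varepsilon$. On the other hand, for $|v|=1$ the right-hand side is $\kappa_k^{-1}$ times the volume of the body with support function $F_\varepsilon|_{\RR v\times\RR^{k-1}}$. This is a polynomial in $\varepsilon$ of degree at most $k$. Its linear coefficient is $\kappa_k^{-1}$ times the integral of $\partial_\varepsilon F_\varepsilon$ over the unit sphere of $\RR v\times\RR^{k-1}$, and so equals $CG(v)$ with $C>0$ independent of $v$. By Klain's theorem, $\psi_\varepsilon$ is a polynomial in $\varepsilon$ with linear coefficient $C\nu$. Thus $\nu|_M=0$, a contradiction.
\end{proof}

\section{Definitions of volume}\label{sec:volumes}

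In this section $\Phi$ is the volume functional of a definition of $k$-volume $\calV$. For an origin-symmetric convex body $K\subset\RR^k$ with non-empty interior and support function $h_K$, we write $\Phi(K)=\Phi(h_K)$. Recall that $\Phi$ is monotone and continuous. To identify $\calV$ with the Holmes-Thompson volume it suffices to show that $\Phi=c\vol$ for some $c$, as the Euclidean normalization then forces $c=1/\kappa_k$.

\subsection{When a Crofton formula holds}
Like Schneider \cite{schneider97}, we test the Crofton formula on polytopal norms. An induction on the number of vertices then determines the volume completely.

\begin{proposition}\label{prop:positive}
If $\calV$ has a non-negative Crofton measure on every $(k+1)$-dimensional Minkowski space, then $\Phi$ is a multiple of $\vol$.
\end{proposition}
\begin{proof}
A translation-invariant measure on lines is given by a finite measure on their directions. Thus for every Minkowski norm $F$ on $\RR^k\times\RR$ there is a measure $m\geq0$ on $S^k$ with
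\begin{equation}\label{eq:crofton}
\Phi\big(z\mapsto F(z,\langle a,z\rangle)\big)=\int_{S^k}|\langle a,y\rangle-s|\,dm(y,s),\qquad a\in\RR^k.
\end{equation}
The total mass of $m$ is bounded by a constant times the integral of the left-hand side over $|a|\leq1$. By approximation and weak compactness, such a measure exists for every norm $F$.

Symmetric polytopes with $2k$ vertices are all linearly equivalent, so there is $c$ with $\Phi=c\vol$ on them. Let $N\geq k$, and assume that $\Phi=c\vol$ on symmetric polytopes with at most $2N$ vertices. A generic symmetric polytope with $2N+2$ vertices has the form $Q_a=\conv(Q\cup\{\pm a\})$, where $Q$ is symmetric and simplicial with $2N$ vertices. Fix such a $Q$, and put
\[f(a)=\Phi(Q_a),\qquad f_0(a)=\vol(Q_a),\qquad a\in\RR^k.\]
By continuity, the induction step reduces to showing that $f=cf_0$.

Taking $F(z,x)=\max(h_Q(z),|x|)$, we see that $f$ is given by the right-hand side of \eqref{eq:crofton}. Cauchy's projection formula for the bipyramid over $Q$ gives
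\begin{equation}\label{eq:cauchy}
f_0(a)=\frac1k\sum_G\vol_{k-1}(G)\,\big|\langle a,u_G\rangle-h_Q(u_G)\big|,
\end{equation}
where $G$ runs over the facets of $Q$ and $u_G$ is the outer unit normal.

Let $U$ be the union of $\Int Q$ and the open cones $\{v+t(v-q):t>0,\ q\in\Int Q\}$, where $v$ runs over the vertices of $Q$. If $a$ lies in the cone at $v$, then $\pm v$ are not vertices of $Q_a$. By the induction hypothesis, $f=cf_0$ on $U$.

We claim that a hyperplane $H$ disjoint from $U$ is spanned by a facet of $Q$ with $N$ vertices. As $H$ misses $\Int Q$, we may write $H=\{\langle\cdot,y\rangle=s\}$ with $s\geq h_Q(y)$. Suppose some vertex $v$ satisfies $-h_Q(y)<\langle v,y\rangle<s$. Then there is $q\in\Int Q$ with $\langle q,y\rangle<\langle v,y\rangle$, and the ray $v+t(v-q)$, $t>0$, meets $H$, which is impossible. Hence all vertices with $\langle v,y\rangle>-h_Q(y)$ lie in $H$. It follows that $s=h_Q(y)$ and that $H$ contains exactly $N$ vertices. These span $\RR^k$ linearly, hence $H$ affinely, proving the claim.

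Now let $(y,s)\in\supp m$ with $y\neq0$, and let $H=\{\langle\cdot,y\rangle=s\}$. The integrands in \eqref{eq:crofton} are convex in $a$ and $m\geq0$, so $f$ is not affine near any point of $H$. If $H$ were not spanned by a facet, then by the claim it would contain a point of $U$ lying on no facet hyperplane. Near that point $f=cf_0$ is affine by \eqref{eq:cauchy}. So $H$ is a facet hyperplane, and
\[f(a)-cf_0(a)=b+\sum_Gb_G\,\big|\langle a,u_G\rangle-h_Q(u_G)\big|\]
for some constants $b,b_G$. They are unique, since $2b_G$ is the jump of the normal derivative across the hyperplane of $G$ at a generic point.

If $N>k$, no facet of $Q$ has $N$ vertices, so every facet hyperplane meets $U$. Then all $b_G$ vanish, and so does $b$. If $N=k$, we may assume that $Q$ is the regular cross-polytope. Its symmetries preserve $f-cf_0$ and permute the facets transitively, so the $b_G$ are all equal and $f-cf_0=b+b'f_0$ for some $b'$. This function vanishes on $U$, where $f_0$ is not constant, so $b=b'=0$.

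Thus $\Phi=c\vol$ on all symmetric polytopes, and by continuity on all symmetric bodies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crofton}]
That (1) implies (3) and (4) is known \cite{SW,AF}. A Crofton measure yields an extension of the form $K\mapsto\int\vol_k(\pi_EK)\,dm(E)$, where $\pi_E$ is the orthogonal projection and $m$ is a finite signed measure on the Grassmannian. So (3) implies (2). If (2) holds, then $\Phi$ extends on all $(k+2)$-dimensional Minkowski spaces by Lemma~\ref{lem:extension}, and is thus admissible. Proposition~\ref{prop:uniqueness}, Lemma~\ref{lem:density} and the continuity of $\Phi$ give (1). Finally, (4) implies (1) by Proposition~\ref{prop:positive}.
\end{proof}

\subsection{When hyperplanes are minimal}
For smooth integrands, the equation expressing the minimality of all hyperplanes is given in \cite{AB}. We apply a weak form of it to a degenerating family of projective metrics, obtained from Busemann's integral-geometric construction.

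\begin{lemma}\label{lem:affine}
Assume condition (3) of Theorem~\ref{thm:minimal}. Then for every symmetric body $K$ and every $\xi\in\RR^k$, the function $g(t)=\Phi(K+t[-\xi,\xi])$ is affine on $[0,\infty)$.
\end{lemma}
\begin{proof}
By \eqref{eq:equivariance} we may take $\xi=e_1$. Denote points of $\RR^k\times\RR$ by $p=(x,y)$ and tangent vectors by $v=(z,w)$. Let $N_j$ be Minkowski norms converging to $h_K(z)+|w|$. Let $\rho_j$ be smooth probability densities on $\RR^{k+1}$ whose supports shrink to $(e_1,0)$. Put
\[F_j(p,v)=N_j(v)+\int\langle p,\eta\rangle\,|\langle v,\eta\rangle|\,\rho_j(\eta)\,d\eta.\]
Let $W$ be a bounded open convex set with closure in $\{x_1>0\}$. For $p\in W$ and $j$ large, the integral is a seminorm in $v$, smooth for $v\neq0$, so $F_j$ is a Finsler metric on $W$. The matrix
\[\frac{\partial^2F_j}{\partial p_i\,\partial v_l}=\int\eta_i\eta_l\sign\langle v,\eta\rangle\,\rho_j(\eta)\,d\eta\]
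is symmetric. By Hamel's criterion (see \cite[Section 4]{AB}), $F_j$ is projective.

The volume of a graph $y=u(x)$ is $\int L_j(x,u,\nabla u)\,dx$, where
\[L_j(x,y,a)=\Phi\big(z\mapsto F_j((x,y),(z,\langle a,z\rangle))\big).\]
These functions are locally Lipschitz, and converge locally uniformly to
\[L(x,a)=\Phi\big(K+[-a,a]+x_1[-e_1,e_1]\big).\]

Take $\psi\in C_c^\infty(\RR^k)$ supported in $\{x_1>0\}$, and a non-negative $\sigma\in C_c^\infty(\RR^k\times\RR)$. Choose $W$ to contain the points $(x,\langle a,x\rangle+b)$ for $x\in\supp\psi$ and $(a,b)\in\supp\sigma$. Add $t\psi$ to each function $\langle a,x\rangle+b$, and let $I(t)$ be the resulting change in the volume of its graph, integrated against $\sigma(a,b)$. A shift of the variables $a,b$ for fixed $x$ gives
\[I(t)=\int L_j(x,\langle a,x\rangle+b,a)\Big[\sigma\big(a-t\nabla\psi,\,b-t(\psi-\langle x,\nabla\psi\rangle)\big)-\sigma(a,b)\Big]\,dx\,da\,db,\]
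so $I$ is smooth near $0$. By minimality, the Lipschitz bound and Fatou's lemma, we have $\liminf_{t\to0}I(t)/|t|\geq0$. Hence $I'(0)=0$. Letting $j\to\infty$,
\[\int L(x,a)\Big[\langle\nabla_a\sigma,\nabla\psi\rangle+(\psi-\langle x,\nabla\psi\rangle)\,\partial_b\sigma\Big]\,dx\,da\,db=0.\]
By linearity this holds for $\sigma$ of arbitrary sign. Since $L$ does not depend on $b,x_2,\dots,x_k$, it says that $\partial_{x_1}\partial_{a_1}L=0$ on $\{x_1>0\}$ in the sense of distributions. As $L$ is continuous, its mixed second differences in $(x_1,a_1)$ vanish for $x_1\geq0$. Finally, $L(x,se_1)=g(s+x_1)$ for $s\geq0$. Thus $g(s+t)+g(0)=g(s)+g(t)$, and $g$ is affine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
That (1) implies (2) is Berck's theorem \cite{berck}, and (2) clearly implies (3). Assume (3), and let $S_1,\dots,S_N$ be centered segments. By Lemma~\ref{lem:affine}, $\Phi(K+\sum_jt_jS_j)$ is a polynomial in $t_1,\dots,t_N\geq0$, of degree at most one in each variable.

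Let $B$ be the Euclidean unit ball, and set $\Phi=0$ on sets with empty interior. Then $\Phi(\varepsilon B+Z)\to\Phi(Z)$ as $\varepsilon\to0$ for every centered zonotope $Z$; for degenerate $Z$ this follows by comparison with thin ellipsoids. Hence $\Phi(\sum_jt_jS_j)$ is also a polynomial of degree at most one in each variable. It is $k$-homogeneous, so
\[\Phi\Big(\sum_jt_jS_j\Big)=\sum_{j_1<\dots<j_k}\Phi(S_{j_1}+\dots+S_{j_k})\,t_{j_1}\cdots t_{j_k}.\]
The same formula holds for $\vol$. All centered parallelepipeds are linearly equivalent, so there is $c$ such that $\Phi=c\vol$ on centered zonotopes, and hence on centered zonoids.

For a centered zonotope $Z$, the function $\Phi(K+tZ)$ is a polynomial in $t\geq0$. It is $O(t^k)$, so its degree is at most $k$. By approximation, $\Phi(K+tB)$ is a polynomial as well. Now let $h_K$ be smooth. Then it is the cosine transform of a continuous even function \cite[Section 3.5]{schneider_book}, so $K+tB$ is a zonoid for large $t$. The polynomials $\Phi(K+tB)$ and $c\vol(K+tB)$ therefore coincide, and $\Phi(K)=c\vol(K)$. Such bodies are dense, which completes the proof.
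\end{proof}

\section{Concluding remarks and open problems}\label{sec:problems}

S.~Ivanov \cite{ivanov} proved that a Finsler disc with unique geodesics has the least Holmes-Thompson area among all Finsler discs whose boundary distances are at least as large. As explained in \cite{AB}, such a filling theorem makes totally geodesic surfaces minimal. By Theorem~\ref{thm:minimal}, it holds for no other definition of area.

The proof that (2) implies (1) in Theorem~\ref{thm:crofton} uses the extension only through the equation in Lemma~\ref{lem:john}, which is preserved under uniform limits of norms. Hence any other definition of $k$-volume fails to extend for a non-empty open set of norms on $\RR^{k+2}$. We do not know whether this set is dense whenever $\Phi/\Phi^{HT}$ is not constant on any open set.

The symmetry of the norms is essential in Theorem~\ref{thm:hadwiger}. For non-symmetric norms, each smooth, symmetric, $1$-homogeneous function of $F(v)$ and $F(-v)$ defines a notion of length, and hence an even $1$-homogeneous valuation satisfying the linear Weyl principle. It remains to classify such families in higher degrees. Another natural problem is to find the analogue of Theorem~\ref{thm:hadwiger} for curvature measures, in the spirit of \cite{FuW}.

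\end{document}
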